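\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\RR}{\mathcal R}
\newcommand{\JJ}{\mathcal J}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pv}{pv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{propo}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Riesz transform and a Rellich-type identity]{The measures with $L^2$-bounded Riesz transform and a Rellich-type identity}
\author{Claude}
\date{Autonomous unpublished manuscript}


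\begin{abstract}
We give a short proof of the inequality of D\k{a}browski and Tolsa
$$\int\!\!\int_0^\infty \beta_{\mu,2}(x,r)^2\,\frac{\mu(B(x,r))}{r^n}\,\frac{dr}r\,d\mu(x)\lesssim \|\RR\mu\|_{L^2(\mu)}^2+\|\mu\|,$$
where $\RR$ is the $n$-dimensional Riesz transform and $\mu$ is a measure in $\R^{n+1}$ with growth of degree $n$ and integrable maximal Riesz transform. No condition on the Wolff energy of $\mu$ is required. The proof rests on an identity which, for a smooth measure $\nu$, expresses $\|\RR\nu\|_{L^2(\nu)}^2$ as a weighted integral of the squared Taylor remainder of the Newtonian potential of $\nu$. It involves no dyadic lattice, corona decomposition or variational argument. The theorem of Nazarov, Tolsa and Volberg is not used, and it follows as a corollary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $n\geq1$ and let $K(x)=x/|x|^{n+1}$ for $x\in\R^{n+1}\setminus\{0\}$. The Riesz transform of a Radon measure $\mu$ in $\R^{n+1}$ and its truncations are
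$$\RR\mu(x)=\int K(x-y)\,d\mu(y),\qquad \RR_\ve\mu(x)=\int_{|x-y|>\ve}K(x-y)\,d\mu(y).$$
The first integral may diverge on $\supp\mu$, where one works instead with
$$\RR_*\mu(x)=\sup_{\ve>0}|\RR_\ve\mu(x)|\qquad\text{and}\qquad \pv\RR\mu(x)=\lim_{\ve\to0}\RR_\ve\mu(x).$$

The David--Semmes problem and the Painlev\'e problem for Lipschitz harmonic functions both lead to the question of how much of the geometry of $\mu$ is controlled by the size of these functions. The answer involves two coefficients. For a ball $B=B(x,r)$, put
$$\theta_\mu(B)=\theta_\mu(x,r)=\frac{\mu(B)}{r^n},\qquad
\beta_{\mu,2}(B)^2=\beta_{\mu,2}(x,r)^2=\inf_L\frac1{r^n}\int_B\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),$$
where $L$ ranges over the affine $n$-planes. We abbreviate
$$\JJ(\mu)=\int\!\!\int_0^\infty\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x).$$

The purpose of this paper is to give a short proof of the following theorem of D\k{a}browski and Tolsa.

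\begin{theorem}\label{teo1}
Let $\mu$ be a finite Radon measure in $\R^{n+1}$ such that
\begin{equation}\label{growth}
\mu(B(x,r))\leq\theta_0\,r^n\quad\text{for all $x\in\supp\mu$ and $r>0$,}
\end{equation}
and such that $\RR_*\mu\in L^1(\mu)$. Then
\begin{equation}\label{main}
\JJ(\mu)\leq C\,\big(\|\pv\RR\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|\big),
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

Finiteness is no restriction, since otherwise the right hand side is infinite. Under these hypotheses the principal value is known to exist $\mu$-a.e.; see \cite{NToV2} and the comments after \cite[Theorem 1.1]{DT2}. This fact serves only to give a meaning to the statement. Our proof applies to any weak $L^1(\mu)$ limit of a sequence $\RR_{\delta_j}\mu$, $\delta_j\to0$, in place of $\pv\RR\mu$.

We will deduce Theorem \ref{teo1} from an estimate for a single truncation, which needs no hypothesis on $\RR_*\mu$.

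\begin{theorem}\label{teo2}
Let $\mu$ be a finite Radon measure in $\R^{n+1}$ satisfying \eqref{growth}. Then, for every $\ve>0$,
$$\int\!\!\int_\ve^\infty\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)\leq C\,\big(\|\RR_\ve\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|\big),$$
where $C$ depends only on $n$.
\end{theorem}

\begin{rem}
Inequality \eqref{main} first appeared in \cite[Theorem 1.1]{DT1}, for measures satisfying a subcritical Wolff-type energy condition on balls, with $C$ depending on the constant in that condition. Tolsa removed the condition in \cite{To}, and the two proofs were later merged and shortened in \cite{DT2}. Theorem \ref{teo1} is this final form.

It also contains the Main Theorem 3.4 of \cite{DT1}, which bounds the sum
$\sum_Q\beta_{\mu,2}(2B_Q)^2\,\Theta(Q)\,\mu(Q)$
over a David--Mattila lattice by the right hand side of \eqref{main} plus a non-negative energy term. There $B_Q\supset Q$ is a ball whose radius is at most $\ell(Q)/2$ and comparable to $\ell(Q)$, and $\Theta(Q)\approx\theta_\mu(2B_Q)$. Hence
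$$\beta_{\mu,2}(2B_Q)^2\,\Theta(Q)\lesssim\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\quad\text{for }(x,r)\in Q\times[2\ell(Q),4\ell(Q)].$$
These product sets are pairwise disjoint, so the sum is at most $C\JJ(\mu)$.
\end{rem}

\begin{rem}\label{remhyp}
The hypothesis $\RR_*\mu\in L^1(\mu)$ is the one in \cite{DT2}. In \cite{DT1} it is written as $\RR_*\mu<\infty$ $\mu$-a.e., and this is not enough. In Appendix \ref{app} we construct measures with $\RR_*\mu<\infty$ $\mu$-a.e.\ for which \eqref{main} fails with any prescribed $C$. They are AD-regular with a fixed constant, that is, $\mu(B(x,r))\approx r^n$ for $x\in\supp\mu$ and $0<r\leq\diam(\supp\mu)$. So they satisfy the Wolff-type condition uniformly, by \cite[Remark 1.5]{DT1}.\footnote{For compactly supported measures that condition has to be read for balls of radius $r\lesssim\diam(\supp\mu)$. If $\mu$ is finite, its right hand side tends to $0$ as $r\to\infty$. Imposing it on all balls would thus leave only the trivial cases $\mu=0$ and $\|\mu\|=\infty$.}
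\end{rem}

\begin{rem}
Suppose that \eqref{growth} holds and that the operators $f\mapsto\RR_\ve(f\mu)$ have norm at most $\Lambda$ in $L^2(\mu)$ for all $\ve>0$. Apply Theorem \ref{teo2} to the restriction of $\mu$ to $2B$, where $B$ is a ball of radius $r(B)$, and let $\ve\to0$. This gives
$$\int_B\int_0^{r(B)}\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)\leq C\,(\Lambda^2+\theta_0^2)\,\mu(2B).$$
For AD-regular measures this Carleson condition characterizes uniform rectifiability \cite{DS}. So we recover the theorem of Nazarov, Tolsa and Volberg \cite{NToV1}.
\end{rem}

Let us compare our argument with the earlier ones. For $n=1$, Theorem \ref{teo1} is due to Azzam and Tolsa \cite{AT}. It relies on the relation between the Cauchy kernel and Menger curvature \cite{Me}, \cite{MV}, which Farag \cite{Fa} showed to have no pointwise analogue for $n\geq2$. The proofs for general $n$ in \cite{DT1}, \cite{To}, \cite{DT2}, the only ones known to us, split a modified David--Mattila lattice into trees of roughly constant density. The roots are counted by a variational method that goes back to \cite{ENV}, and \cite{NToV1} is applied inside each tree. The recent preprint \cite{OA} treats higher codimensions by compactness and propagation of flatness, but only for AD-regular measures. The converse of \eqref{main} was proved in \cite{AT} and \cite{Gi}, and it plays no role here.

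We replace this machinery by an identity. Let $\nu$ be a measure with a smooth, compactly supported density, and let $u$ be its Newtonian potential, normalized so that $\nabla u=\RR\nu$. In Section \ref{sec2} we show that
\begin{equation}\label{identity}
\int|\RR\nu|^2\,d\nu=\frac{n+1}{\omega_n}\iint\frac{|u(y)-u(x)-\nabla u(x)\cdot(y-x)|^2}{|x-y|^{n+3}}\,dx\,d\nu(y),
\end{equation}
where $\omega_n$ is the area of the unit sphere $\Sn$. The integrand on the right is non-negative, so each location and scale can be examined separately. If the Taylor remainder is integrated in $x$ against a derivative of a bump function adapted to a ball $B$, the term $u(y)$ disappears and an affine function of $y$ is left. Its zero set is the plane that we use to estimate $\beta_{\nu,2}(B)$ in Section \ref{sec3}. Theorem \ref{teo2} then follows by mollification (Section \ref{sec4}), and Theorem \ref{teo1} by a Cotlar type inequality (Section \ref{sec5}). Apart from calculus, the only tool is the $L^2$ bound for the centered maximal operator.

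Several of the ingredients have known sources. For fixed $y$, the computation behind \eqref{identity} is the Rellich--Pohozaev integration by parts that yields Weiss's monotonicity formula for homogeneity one \cite{We}. The idea of bounding $\beta$ coefficients by the failure of a function to be homogeneous about the points of a measure is due to Naber and Valtorta \cite[Theorem 7.1]{NV}. Edelen and Engelstein \cite[Theorem 5.1]{EE} carried it out for Weiss's energy, and Lemma \ref{lemplane} is an elementary estimate of this type. Section \ref{sec5} is the usual argument for non-doubling measures, as in \cite{NTrV} and \cite[Lemma 6.2]{DT1}. What appears to be new is that, for the potential of an arbitrary smooth measure $\nu$, the error term in Weiss's formula becomes a multiple of $\|\RR\nu\|_{L^2(\nu)}^2$ when the center is integrated against $\nu$.

\medskip

Throughout, $a\lesssim b$ means that $a\leq Cb$ with $C$ depending only on $n$, and $a\approx b$ means that $a\lesssim b\lesssim a$. Balls are closed; this choice affects neither \eqref{growth} nor $\JJ(\mu)$.

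\section{The Newtonian potential and the Main Lemma}\label{sec2}

In this section and the next, $\nu=f\,dx$ with $0\leq f\in C_c^\infty(\R^{n+1})$. Let $\Phi(x)=\log|x|$ if $n=1$ and $\Phi(x)=|x|^{1-n}/(1-n)$ if $n\geq2$, so that $\nabla\Phi=K$. The potential $u=\Phi*f$ is smooth and satisfies
$$\nabla u=\RR\nu,\qquad\Delta u=\omega_n f.$$
As $|x|\to\infty$, we have $u(x)=O(\log|x|)$ and $\nabla u(x)\to0$. We denote the Taylor remainder of $u$ by
$$D(x,y)=u(y)-u(x)-\nabla u(x)\cdot(y-x).$$

\begin{mlemma}\label{mainlemma}
With the notation above,
$$\iint\frac{D(x,y)^2}{|x-y|^{n+3}}\,dx\,d\nu(y)=\frac{\omega_n}{n+1}\int|\RR\nu|^2\,d\nu.$$
\end{mlemma}

\begin{proof}
We first show that, for every $y\in\R^{n+1}$,
\begin{equation}\label{fixedy}
(n+1)\int\frac{D(x,y)^2}{|x-y|^{n+3}}\,dx=\omega_n\int\frac{D(x,y)}{|x-y|^{n+1}}\,d\nu(x).
\end{equation}
The right hand side converges absolutely, because $D(x,y)=O(|x-y|^2)$ near $y$. Write $x=y+r\xi$ with $r=e^t$ and $\xi\in\Sn$, and define $w$ by
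$$u(x)-u(y)=r\,w(t,\xi).$$
Then $\partial_ru=w+w_t$ and $r\,\partial_r^2u=w_t+w_{tt}$. Let $\nabla_\xi$ and $\Delta_\xi$ be the gradient and the Laplacian of $\Sn$. Since $\Delta=\partial_r^2+nr^{-1}\partial_r+r^{-2}\Delta_\xi$, we get
$$D(x,y)=r\,\partial_ru-r\,w=r\,w_t,\qquad r\,\Delta u(x)=w_{tt}+(n+1)\,w_t+n\,w+\Delta_\xi w.$$
We multiply these two equations and integrate by parts on the sphere:
\begin{equation}\label{weiss}
\int_{\Sn}D(x,y)\,\Delta u(x)\,d\xi=(n+1)\int_{\Sn}w_t^2\,d\xi+W'(t),
\end{equation}
where
$$W(t)=\frac12\int_{\Sn}\big(w_t^2+n\,w^2-|\nabla_\xi w|^2\big)\,d\xi.$$

Note that $w_t=\xi\cdot\nabla u(x)-w$ and that $\nabla_\xi w$ is the tangential part of $\nabla u(x)$. As $t\to+\infty$, the functions $w$, $w_t$ and $\nabla_\xi w$ therefore tend uniformly to $0$, and so $W(t)\to0$. As $t\to-\infty$, we have $w_t\to0$ uniformly and $w\to a\cdot\xi$ in $C^1(\Sn)$, where $a=\nabla u(y)$. Since $|\nabla_\xi(a\cdot\xi)|^2=|a|^2-(a\cdot\xi)^2$,
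$$\lim_{t\to-\infty}W(t)=\frac12\int_{\Sn}\big((n+1)(a\cdot\xi)^2-|a|^2\big)\,d\xi=0.$$
Now \eqref{fixedy} follows by integrating \eqref{weiss} over $t\in\R$, because $dt\,d\xi=|x-y|^{-n-1}dx$ and $w_t=D(x,y)/|x-y|$.

Next we integrate \eqref{fixedy} with respect to $d\nu(y)$. On the right hand side we write
$$\frac{D(x,y)}{|x-y|^{n+1}}=\frac{u(y)-u(x)}{|x-y|^{n+1}}+\nabla u(x)\cdot K(x-y).$$
Both terms are $O(|x-y|^{-n})$ for $x,y\in\supp\nu$, so both are integrable with respect to $\nu\times\nu$. The first is antisymmetric in $x$ and $y$, and its integral vanishes. The integral of the second is $\int\nabla u\cdot\RR\nu\,d\nu=\int|\RR\nu|^2\,d\nu$.
\end{proof}

\section{The \texorpdfstring{$\beta$}{beta} coefficients of a smooth measure}\label{sec3}

For $y\in\R^{n+1}$ and $r>0$, let
$$h_r(y)=\frac1{r^{n+3}}\int_{B(y,3r)}D(x,y)^2\,dx.$$
By Fubini and Main Lemma \ref{mainlemma},
\begin{equation}\label{hsum}
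\int_0^\infty\!\!\int h_r\,d\nu\,\frac{dr}r=\frac{3^{n+3}}{n+3}\iint\frac{D(x,y)^2}{|x-y|^{n+3}}\,dx\,d\nu(y)\approx\|\RR\nu\|_{L^2(\nu)}^2.
\end{equation}

\begin{lemma}\label{lemplane}
Let $B$ be a ball of radius $r$ with $\nu(B)>0$. There is an $n$-plane $L$ such that
\begin{equation}\label{plane}
\theta_\nu(B)^2\,\Big(\frac{\dist(y,L)}r\Big)^2\lesssim h_r(y)\quad\text{for all $y\in B$.}
\end{equation}
\end{lemma}

\begin{proof}
Take a smooth function $\varphi$ with $\chi_B\leq\varphi\leq\chi_{2B}$ and $|\nabla\varphi|\lesssim1/r$. Since
$$-\int\nabla u\cdot\nabla\varphi\,dx=\omega_n\int\varphi\,d\nu\geq\omega_n\,\nu(B),$$
there is an index $i$ such that $-\int\partial_iu\,\partial_i\varphi\,dx\gtrsim\nu(B)$. Set
$$A(y)=\int D(x,y)\,\partial_i\varphi(x)\,dx.$$
As $\int\partial_i\varphi\,dx=0$, the term $u(y)$ in $D(x,y)$ contributes nothing to this integral. The other terms are affine in $y$. Thus $A$ is an affine function, and
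$$|\nabla A|\geq\partial_iA=-\int\partial_iu\,\partial_i\varphi\,dx\gtrsim\nu(B).$$
So $L=\{A=0\}$ is an $n$-plane and $|A(y)|\gtrsim\nu(B)\dist(y,L)$. If $y\in B$, then $2B\subset B(y,3r)$, and Cauchy--Schwarz gives
$$\nu(B)^2\dist(y,L)^2\lesssim A(y)^2\lesssim r^{n-1}\int_{2B}D(x,y)^2\,dx\leq r^{2n+2}\,h_r(y).$$
This is \eqref{plane}.
\end{proof}

\begin{lemma}\label{lemsmooth}
We have $\JJ(\nu)\lesssim\|\RR\nu\|_{L^2(\nu)}^2$.
\end{lemma}

\begin{proof}
Let $x\in\supp\nu$ and $r>0$. Averaging \eqref{plane} over $B=B(x,r)$ with respect to $\nu$, we obtain
$$\beta_{\nu,2}(x,r)^2\,\theta_\nu(x,r)\lesssim\frac1{\nu(B(x,r))}\int_{B(x,r)}h_r\,d\nu.$$
Hence, by Fubini,
$$\int\beta_{\nu,2}(x,r)^2\,\theta_\nu(x,r)\,d\nu(x)\lesssim\int h_r(y)\bigg(\int_{B(y,r)}\frac{d\nu(x)}{\nu(B(x,r))}\bigg)d\nu(y).$$
Split $B(y,r)$ into at most $C(n)$ Borel sets $E_j$ of diameter at most $r$. For $x\in E_j$ we have $\nu(B(x,r))\geq\nu(E_j)$, so each $E_j$ contributes at most $1$ to the inner integral. The right hand side is therefore at most $C(n)\int h_r\,d\nu$. It remains to integrate against $dr/r$ and to use \eqref{hsum}.
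\end{proof}

\section{The approximating measure \texorpdfstring{$\nu$}{nu} and the proof of Theorem \ref{teo2}}\label{sec4}

From now on $\mu$ is finite and satisfies \eqref{growth}. Summing over dyadic annuli, we find that, for $x\in\supp\mu$ and $r>0$,
\begin{equation}\label{annuli}
\int_{B(x,r)}\frac{d\mu(y)}{|x-y|^{n-1}}\lesssim\theta_0\,r,\qquad\int_{|x-y|>r}\frac{d\mu(y)}{|x-y|^{n+1}}\lesssim\frac{\theta_0}r.
\end{equation}
Since $|\nabla K(z)|\lesssim|z|^{-n-1}$, the second bound implies
\begin{equation}\label{tail}
\int_{|x-y|>2r}|K(x'-y)-K(x-y)|\,d\mu(y)\lesssim\theta_0\quad\text{if }|x'-x|\leq r.
\end{equation}

Fix $\ve>0$. In proving Theorem \ref{teo2} we may assume that $\mu$ has compact support. Indeed, let $\mu_k$ be the restriction of $\mu$ to $B(0,k)$. Then $|\RR_\ve\mu_k-\RR_\ve\mu|\leq\ve^{-n}\|\mu-\mu_k\|\to0$. Also, on any fixed ball the coefficients of $\mu_k$ equal those of $\mu$ for large $k$. So the estimate for the measures $\mu_k$ passes to $\mu$ by Fatou's lemma.

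Fix a smooth radial function $\phi\geq0$ supported in $B(0,1)$ with $\int\phi\,dx=1$. Put $\phi_\ve(z)=\ve^{-n-1}\phi(z/\ve)$ and
$$\nu=(\phi_\ve*\mu)\,dx.$$
Lemma \ref{lemsmooth} applies to $\nu$, and for every Borel function $F\geq0$,
\begin{equation}\label{conv}
\int F\,d\nu=\iint F(x+z)\,\phi_\ve(z)\,dz\,d\mu(x).
\end{equation}

\begin{lemma}\label{lemtransf}
Let $x\in\supp\mu$ and $|x'-x|\leq\ve$. Then:
\begin{itemize}
\item[(a)] $\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\lesssim\beta_{\nu,2}(x',3r)^2\,\theta_\nu(x',3r)$ for all $r\geq\ve$;
\item[(b)] $|\RR\nu(x')-\RR_\ve\mu(x)|\lesssim\theta_0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $F\geq0$ is convex, then $F(y)\leq\int F(y+z)\,\phi_\ve(z)\,dz$ by Jensen's inequality. For $y\in B(x,r)$ and $|z|\leq\ve\leq r$, the point $y+z$ lies in $B(x',3r)$. So, by \eqref{conv},
$$\int_{B(x,r)}F\,d\mu\leq\int_{B(x',3r)}F\,d\nu.$$
Taking $F=1$ and $F=\dist(\cdot,L)^2$, with $L$ an arbitrary $n$-plane, we get (a).

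For (b), write $\RR\nu(x')=\int(K*\phi_\ve)(x'-y)\,d\mu(y)$. We have $|K*\phi_\ve|\lesssim\ve^{-n}$ everywhere. Moreover $K*\phi_\ve=K$ outside $B(0,\ve)$, because $K$ is harmonic away from the origin and $\phi$ is radial. Thus $B(x,2\ve)$ contributes $O(\theta_0)$ to each of $\RR\nu(x')$ and $\RR_\ve\mu(x)$, while the contributions of its complement differ by $O(\theta_0)$, by \eqref{tail}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo2}]
We take $x'=x+z$ in Lemma \ref{lemtransf} and integrate against $\phi_\ve(z)\,dz\,d\mu(x)$, as in \eqref{conv}. Using first (a), then Lemma \ref{lemsmooth}, and then (b), we obtain
\begin{align*}
\int\!\!\int_\ve^\infty\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x)
&\lesssim\JJ(\nu)\lesssim\int|\RR\nu|^2\,d\nu\\
&\lesssim\|\RR_\ve\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|.\qedhere
\end{align*}
\end{proof}

\section{A Cotlar type inequality and the proof of Theorem \ref{teo1}}\label{sec5}

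Consider the centered maximal operator
$$\MM_\mu g(x)=\sup_{r>0}\frac1{\mu(B(x,r))}\int_{B(x,r)}|g|\,d\mu.$$
For every Radon measure $\mu$ in $\R^{n+1}$, it is bounded in $L^2(\mu)$ with a constant depending only on $n$ \cite[Theorem 2.19]{Ma}.

\begin{lemma}\label{lemcotlar}
Suppose that $\RR_{\delta_j}\mu\to g$ weakly in $L^1(\mu)$ for some sequence $\delta_j\to0$. Then
$$\RR_*\mu(x)\lesssim\MM_\mu g(x)+\theta_0\quad\text{for all $x\in\supp\mu$.}$$
\end{lemma}

\begin{proof}
Fix $x\in\supp\mu$ and $\ve>0$. Let $k\geq0$ be the least integer such that $r=2^k\ve$ satisfies $\theta_\mu(x,2r)\leq2\,\theta_\mu(x,r)$. It exists because $0<\theta_\mu(x,\cdot)\leq\theta_0$. By minimality, $\theta_\mu(x,2^i\ve)\leq2^{i-k}\theta_0$ for $0\leq i\leq k$, and so
\begin{equation}\label{doubling}
|\RR_\ve\mu(x)-\RR_r\mu(x)|\leq2^n\sum_{i=1}^k\theta_\mu(x,2^i\ve)\lesssim\theta_0.
\end{equation}

Let $B=B(x,r)$, let $\psi$ be a $(1/r)$-Lipschitz function with $\chi_B\leq\psi\leq\chi_{2B}$, and let $0<\delta<r$. As $K$ is odd,
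$$\int\psi\,\RR_\delta(\chi_{4B}\mu)\,d\mu=\frac12\iint_{\substack{y,z\in4B\\|y-z|>\delta}}K(y-z)\,\big(\psi(y)-\psi(z)\big)\,d\mu(y)\,d\mu(z).$$
The integrand is at most $r^{-1}|y-z|^{1-n}$ in modulus, and it vanishes unless $y$ or $z$ lies in $2B$. By \eqref{annuli}, the integral is $O(\theta_0\,\mu(2B))$. Further, \eqref{tail} and \eqref{growth} give
$$|\RR_\delta(\chi_{(4B)^c}\mu)(y)-\RR_r\mu(x)|\lesssim\theta_0\quad\text{for $y\in2B$.}$$
Together, the two estimates yield
$$|\RR_r\mu(x)|\int\psi\,d\mu\leq\bigg|\int\psi\,\RR_\delta\mu\,d\mu\bigg|+C\,\theta_0\,\mu(2B).$$
We let $\delta=\delta_j\to0$ and note that $\int\psi\,d\mu\geq\mu(B)\geq2^{-n-1}\mu(2B)$, by the choice of $r$. It follows that $|\RR_r\mu(x)|\lesssim\MM_\mu g(x)+\theta_0$. By \eqref{doubling}, the same bound holds for $|\RR_\ve\mu(x)|$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo1}]
Since $\RR_*\mu\in L^1(\mu)$, dominated convergence shows that $\RR_\delta\mu\to\pv\RR\mu$ in $L^1(\mu)$. By Lemma \ref{lemcotlar} and the maximal theorem,
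$$\sup_{\ve>0}\|\RR_\ve\mu\|_{L^2(\mu)}^2\lesssim\|\pv\RR\mu\|_{L^2(\mu)}^2+\theta_0^2\,\|\mu\|.$$
We insert this in Theorem \ref{teo2} and let $\ve\to0$. Monotone convergence gives \eqref{main}.
\end{proof}

\appendix

\section{The assumption on the maximal Riesz transform}\label{app}

Here we justify Remark \ref{remhyp}. The proofs above do not depend on this appendix.

\begin{propo}
For every $N\geq1$ there is a probability measure $\mu$ in $\R^{n+1}$, AD-regular with a constant depending only on $n$, such that $\RR_*\mu<\infty$ $\mu$-a.e.\ and
$$\|\pv\RR\mu\|_{L^2(\mu)}\lesssim1,\qquad\JJ(\mu)\gtrsim N.$$
\end{propo}

The truncated Riesz transforms of a Cantor measure form a planar random walk, and we stop the construction of the measure when the walk returns near the origin. We use two facts from ergodic theory. Let $T$ be a Bernoulli shift on finitely many symbols, let $F$ be an $\R^2$-valued H\"older function with mean zero, and let $S_k=\sum_{j=0}^{k-1}F\circ T^j$. First, $S_k/\sqrt k$ converges in law to a centered, possibly degenerate, Gaussian vector (apply the central limit theorem of \cite[Chapter 4]{PP} to each $a\cdot F$, $a\in\R^2$). Second, the partial sums of any ergodic stationary sequence in $\R^2$ with this property satisfy $\liminf_k|S_k|=0$ almost surely \cite{Co}, \cite{Sc}.

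\begin{proof}
Suppose first that $n=1$. Let $E\subset[0,1]^2$ be the four corner Cantor set of ratio $1/4$, and let $\sigma$ be its natural probability measure. By a square we mean one of the squares in the construction of $E$. A square $Q$ of generation $k$ has side length $\ell(Q)=4^{-k}=\sigma(Q)$, and two disjoint squares $P,Q$ are at distance at least $2\max(\ell(P),\ell(Q))$. For $x\in E$, let $Q_k(x)$ be the square of generation $k$ that contains $x$, and put
$$S_k(x)=\int_{E\setminus Q_k(x)}K(x-y)\,d\sigma(y).$$
Let $T$ map each quarter of $E$ onto $E$ by a homothety. This is a Bernoulli shift, and by scaling $S_k=\sum_{j=0}^{k-1}S_1\circ T^j$. The function $S_1$ is Lipschitz on $E$, and it has mean zero because $K$ is odd. Hence $\liminf_k|S_k|=0$ $\sigma$-a.e.

Consider the squares $Q$, of any generation $k\geq N$, that contain a point $x_Q\in E$ with $|S_k(x_Q)|\leq1$. Let $\FF$ be the family of the maximal ones. They are disjoint and cover $\sigma$-almost all of $E$. Let $\mu_Q$ be the uniform measure of mass $\ell(Q)$ on the circle $\Gamma_Q$ inscribed in $Q$, and set
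$$\mu=\sum_{Q\in\FF}\mu_Q.$$
Then $\mu(P)=\ell(P)$ for every square $P$ not strictly contained in a member of $\FF$. It follows that $\mu$ is an AD-regular probability measure, with an absolute constant.

If $P$ has generation less than $N$, each of its four children has mass $\ell(P)/4$, and any line is at distance at least $\ell(P)/4$ from one of them. So $\beta_{\mu,2}(x,r)^2\,\theta_\mu(x,r)\gtrsim1$ for $x\in P$ and $2\ell(P)\leq r\leq4\ell(P)$. Therefore $\JJ(\mu)\gtrsim N$.

Each circle $\Gamma_Q$ is at positive distance from the rest of $\supp\mu$. So at every $x\in\Gamma_Q$ we have $\RR_*\mu(x)<\infty$ and
$$\pv\RR\mu(x)=\pv\RR\mu_Q(x)+\RR(\chi_{E\setminus Q}\,\sigma)(x)+\sum_{P\in\FF\setminus\{Q\}}\RR(\mu_P-\chi_P\,\sigma)(x).$$
The first term is $O(1)$ by scaling. The second differs from $S_k(x_Q)$ by $O(1)$, where $k$ is the generation of $Q$, so it is $O(1)$ too. Since $\mu_P$ and $\chi_P\,\sigma$ have the same mass, the last sum is $O(G(x))$, where
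$$G(x)=\sum_{P\in\FF}\frac{\ell(P)\,\mu(P)}{(\ell(P)+\dist(x,P))^2}.$$
For $0\leq h\in L^2(\mu)$, summing over dyadic annuli around each $P$ gives
$$\int G\,h\,d\mu\lesssim\sum_{P\in\FF}\mu(P)\inf_{\Gamma_P}\MM_\mu h\leq\int\MM_\mu h\,d\mu\lesssim\|h\|_{L^2(\mu)}.$$
By duality $\|G\|_{L^2(\mu)}\lesssim1$, which settles the case $n=1$.

For $n\geq2$, let $\widetilde\mu$ be the product of $\mu$ with Lebesgue measure on $I=[0,1]^{n-1}$. It is AD-regular. Consider an $n$-plane with unit normal $(a,a')\in\R^2\times\R^{n-1}$. If $|a|\geq1/2$ we apply the planar lower bound on each slice $\R^2\times\{y'\}$, and otherwise we integrate first in $y'$. In both cases we get $\beta_{\widetilde\mu,2}\gtrsim1$ at the same scales as before, so $\JJ(\widetilde\mu)\gtrsim N$. Finally,
$$\int_{\R^{n-1}}K(z,z')\,dz'=c_n\,(z/|z|^2,0)\quad\text{for }z\in\R^2\setminus\{0\}.$$
Hence, for $x\in\Gamma_Q$ and $x'$ in the interior of $I$, we have $\RR_*\widetilde\mu(x,x')<\infty$, and $\pv\RR\widetilde\mu(x,x')$ differs from $c_n(\pv\RR\mu(x),0)$ by at most
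$$\int_{\R^{n-1}\setminus I}\int|K(x-y,x'-y')|\,d\mu(y)\,dy'\lesssim\log\frac2{\dist(x',\partial I)}.$$
This function is square integrable on $I$, so $\|\pv\RR\widetilde\mu\|_{L^2(\widetilde\mu)}\lesssim1$.
\end{proof}

\end{document}
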